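\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{A proper uniform algebra with the similarity property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Uniform algebra; Similarity degree; Completely bounded homomorphism;
Dual operator algebra; $W^*$-dilation}

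\begin{abstract}
We construct a uniform algebra $A\neq C(X)$ such that every bounded unital
homomorphism $u:A\to B(H)$ is similar to a completely contractive one. In fact
$\|u\|_{cb}\le 4\|u\|^3$. This answers a question of Pisier, and shows that his
lower bound of three for the similarity degree of a proper uniform algebra is
attained. The algebra is separable, antisymmetric and Dirichlet. Its second dual
is a non-selfadjoint dual operator algebra with a commutative $W^*$-cover, and
satisfies the same estimate for weak$^*$-continuous homomorphisms. The main step
is a factorization of matrices whose factors depend on the matrix in a
non-analytic way, but whose averaged tensor depends on it linearly.
\end{abstract}

\maketitle

\section{Introduction and Notation}

An operator algebra has two natural classes of Hilbert modules: those on which it
acts boundedly, and those on which it acts completely contractively. Modules of
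the second kind can be studied through the selfadjoint algebras that the given
algebra generates. The similarity problem asks whether the two classes agree up to
isomorphism. By a theorem of Paulsen \cite{Pa}, they do exactly when every bounded
unital homomorphism into $B(H)$ is completely bounded, and the algebra is then said
to have the {\em similarity property}. It is classical that $C(X)$ has this
property. For general $C^*$-algebras the question is Kadison's problem, a positive
solution of which was recently announced in \cite{OAI}. For the disc algebra it is
Halmos's problem on polynomially bounded operators, which Pisier solved in the
negative \cite{P1}.

In \cite{P2} Pisier showed that the similarity property always comes with an
estimate $\|u\|_{cb}\le K\|u\|^d$. The best exponent is an integer $d(A)$, the
{\em similarity degree}, and it measures the length of certain factorizations of
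matrices over $A$ (see also \cite{P3}). One puts $d(A)=\infty$ if the property
fails. The degree is infinite for the disc, polydisc and ball algebras, and it is
at most two for $C(X)$. This led Pisier to ask whether every proper uniform algebra
has a bounded homomorphism which is not completely bounded; that is, whether the
similarity property characterizes $C(X)$ among uniform algebras (see the
introduction and Section 5 of \cite{P2}). He proved that a proper uniform algebra
cannot have degree less than three. Later Kislyakov \cite{Ki} found homomorphisms
that are bounded but not completely bounded on martingale algebras built from any
uniform algebra with a nonzero bounded point derivation. To our knowledge these are
the strongest general results on the question, and no proper uniform algebra of
finite degree was known.

In the present paper we answer Pisier's question in the negative. We construct a
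proper uniform algebra $A$ such that
\[
\|u\|_{cb}\le 4\,\|u\|^3
\]
for all bounded unital homomorphisms $u:A\to B(H)$. Thus $d(A)=3$, the least
possible value. Like the disc algebra, $A$ is a separable Dirichlet algebra whose
only real-valued elements are the constants. In Section 2 we prove a linear lifting
theorem for factorizations of length three. In Section 3 we use it to adjoin the
factors of a given matrix of polynomials as new variables, while keeping control of
an annihilating measure. In Section 4 we iterate this step and prove the main
theorem. Section 5 gives the version for dual operator algebras.

One step of the proof resembles Kashyap's use of the $W^*$-dilation in
\cite{K}, which builds on Blecher's maximal $C^*$-dilation \cite{B}. There a module
over a non-selfadjoint algebra is placed inside its dilation, a module over a
generated $W^*$-algebra. One computes in the dilation, and then recognizes that the
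outcome belongs to the original module. Something similar holds for the tensor formed by the
factors of a matrix. The factors are chosen by measurable operations, which are
available only in the generated $W^*$-algebra, but the averaged tensor lies in the
undilated module (see Remark \ref{dil}). Our modules are free, and none of the theorems
of \cite{K} on functors is needed.

Several ideas are borrowed. Factorizations into scalar and diagonal matrices
come from \cite{BP} and \cite{P2}. The one in Section 2 combines the algebra of
quantum teleportation \cite{Tel} with Kilian's device of hiding a group element
behind a random one \cite{Kil}, and it was suggested by the quantum garbled circuits
of Brakerski and Yuen \cite{BY}. A precursor of our lifting theorem is the
complemented copy of $\ell^2$ in $\ell^\infty\widehat\otimes_\pi\ell^\infty$ found
in \cite{CPV}. Building a uniform algebra by repeatedly adjoining variables is
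Cole's method \cite{C}. Izzo \cite{I} used a truncated form of it, without an
averaging operator, to construct a proper uniform algebra that is Dirichlet on its
maximal ideal space. Our Proposition \ref{dir} is a smooth variant of his
truncation. It is needed for the Dirichlet property but not for the factorization.

We refer to \cite{BLM} for operator algebras and to \cite{G} for uniform algebras.
A {\em uniform algebra} on a compact Hausdorff space $X$ is a closed unital
subalgebra $A$ of $C(X)$ that separates points. It is {\em proper} if $A\ne C(X)$,
{\em antisymmetric} if its real-valued elements are constant, and {\em Dirichlet} if
$\operatorname{Re}A$ is dense in $C_{\mathbb R}(X)$. The norm on $M_n(A)$ is that of
$C(X,M_n)$, and $u_n$ denotes the entrywise extension of a map $u$ to $n\times n$
matrices. A {\em dual operator algebra} $M$ is a unital weak$^*$-closed algebra of
operators. A {\em $W^*$-cover} of $M$ is a $W^*$-algebra which contains $M$ as a
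weak$^*$-closed subalgebra and is generated by it.

We write $\tr$ for the normalized trace on $M_n$, $\mathbb B_n$ for the open unit
ball of $M_n$ in the operator norm, $\D$ for the open unit disc, and $\Z_m$ for the
integers modulo $m$. Polynomials are holomorphic unless they are called real.
Integrals over $\C^N$, and the norm $\|\cdot\|_1$ there, are taken with respect to
Lebesgue measure.

\section{Factorization over a generated $W^*$-algebra and a linear lifting}

We start with the products that control completely bounded norms.

\begin{definition}
For a uniform algebra $A$, let $\F_n(A)$ be the set of elements of $M_n(A)$ of the
form
\[
\alpha_0D_1\alpha_1D_2\alpha_2D_3\alpha_3,
\]
where the $\alpha_i$ are rectangular scalar matrices of norm at most one, and the
$D_i$ are finite diagonal matrices with entries in the closed unit ball of $A$.
\end{definition}

The next lemma is standard.

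\begin{lemma}\label{convex}
The set $\F_n(A)$ is convex, and it contains every $x\in M_n(A)$ with
$\|x\|\le n^{-2}$. If $u:A\to B(H)$ is a bounded homomorphism, then
$\|u_n(y)\|\le\|u\|^3$ for $y\in\F_n(A)$.
\end{lemma}

\begin{proof}
Given factorizations of $y$ and $y'$, we factor $ty+(1-t)y'$ by using the row
$[\sqrt t\,\alpha_0\ \ \sqrt{1-t}\,\alpha_0']$ as first factor, the analogous column
as last factor, and direct sums in between. If $\|x\|\le n^{-2}$, then $x$ is the
average of the $n^2$ matrices $e_{ij}\otimes n^2x_{ij}$, each of which has a
factorization with $1\times1$ diagonal factors. Finally, $u_n(y)$ is obtained by
applying $u$ to the entries of the $D_i$, and each of the resulting diagonal
operators has norm at most $\|u\|$.
\end{proof}

\begin{definition}\label{length}
Let $I_1,I_2,I_3$ be finite sets. A trilinear map
$\Phi:\ell^\infty(I_1)\times\ell^\infty(I_2)\times\ell^\infty(I_3)\to M_n$ has
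{\em length three} if
\[
\Phi(h,g,f)=\alpha_0\Delta_1(h)\alpha_1\Delta_2(g)\alpha_2\Delta_3(f)\alpha_3 ,
\]
where the $\alpha_i$ are fixed scalar contractions, and each $\Delta_i(\cdot)$ is a
diagonal matrix whose diagonal entries are fixed coordinates of its argument,
repetitions being allowed.
\end{definition}

If the coordinates of $h,g,f$ are replaced by functions in the closed unit ball of
$A$, then $\Phi(h,g,f)$ becomes an element of $\F_n(A)$. We write
\[
E=\ell^\infty(I_1)\otimes\ell^\infty(I_2)\otimes\ell^\infty(I_3),
\]
with the Banach space projective tensor norm. We identify elements of $E$ with
functions on $I_1\times I_2\times I_3$, and trilinear maps with linear maps on $E$.

We will need the following well known dual form of Khintchine's inequality.

\begin{lemma}\label{kh}
Let $\theta=(\theta_j)$ be uniformly distributed on $\{-1,1\}^m$, and let $v\in\C^m$
have Euclidean norm one. Then there is a function $F:\{-1,1\}^m\to\C$ with
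$|F|\le\sqrt3$ and $\Ex[\theta_jF(\theta)]=v_j$ for all $j$.
\end{lemma}

\begin{proof}
For $S=\sum_j c_j\theta_j$ we have $\Ex|S|^2=\|c\|_2^2$ and
$\Ex|S|^4\le3\|c\|_2^4$. H\"older's inequality
$\Ex|S|^2\le(\Ex|S|)^{2/3}(\Ex|S|^4)^{1/3}$ gives $\|c\|_2\le\sqrt3\,\Ex|S|$. Hence
$S\mapsto\sum_j c_jv_j$ has norm at most $\sqrt3$ on a subspace of $L^1$. Apply the
Hahn-Banach theorem.
\end{proof}

The point of the following theorem is that $s$ is complex linear, with a bound
independent of $n$.

\begin{theorem}\label{lift}
For every $n$ there are finite sets $I_1,I_2,I_3$, a map $\Phi:E\to M_n$ of length
three, and a complex linear map $s:M_n\to E$, such that $\Phi\circ s$ is the
identity and $\|s\|\le 7/4$.
\end{theorem}

\begin{proof}
Put $m=n^2$ and $\delta=1/100$. Let $(W_p)_{p\in\Z_m}$ be any enumeration of the
$n^2$ Weyl unitaries in $M_n$, that is, the products of a power of the cyclic shift
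and a power of the diagonal matrix of $n$th roots of unity. They form an orthonormal
basis for the inner product $\tr(y^*x)$, and
\begin{equation}\label{weyl}
\sum_p\tr(W_p^*x)W_p=x,\qquad \frac1m\sum_pW_p^*xW_p=\tr(x)1\qquad(x\in M_n).
\end{equation}
Let $\mu$ be Haar probability measure on the unitary group $U(n)$. Partition $U(n)$,
up to a null set, into finitely many Borel sets $O_l$, $l\in\Z_L$, of positive
measure and of diameter at most $\delta$. Set
\[
c_l=\frac1{\mu(O_l)}\int_{O_l}y\,d\mu(y).
\]
Since $c_l$ is within $\delta$ of a unitary, it is invertible, and
$\beta_l=(1-\delta)c_l^{-1}$ is a contraction. Let $\zeta=e^{2\pi i/m}$ and
$\omega=e^{2\pi i/L}$, and let
\[
I_1=\Z_m\times\Z_L,\qquad I_2=\Z_m\times\Z_m\times\Z_L,\qquad I_3=\Z_m\times\Z_m .
\]
Below, $p,p',j,a,b$ range over $\Z_m$, and $t,t',l,l'$ range over $\Z_L$. Define
\begin{align*}
R_j(f)&=\frac1m\sum_{a,b}\zeta^{-bj}f(a,b)\,W_{j+a},\\
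\Phi(h,g,f)&=\frac1{m^2L^2}\sum_{p,j}\ \sum_{l,t,t'}\omega^{(t'-t)l}\,
h(p,t')\,g(p,j,t)\,\beta_lR_j(f)W_p .
\end{align*}

First we check that $\Phi$ has length three. Give $I_2$ and $I_3$ their uniform
probability measures, and put $K_i=L^2(I_i,\C^n)$ for $i=2,3$. Let
$\alpha_3:\C^n\to K_3$ be the inclusion of the constants, and let
$\alpha_0:K_2\to\C^n$ take the mean. Define $\alpha_2:K_3\to K_2$ and
$\alpha_1:K_2\to K_2$ by
\begin{align*}
\alpha_2(f\otimes\xi)(p,j,t)&=R_j(f)W_p\xi,\\
(\alpha_1G)(p,j,t')&=\frac1L\sum_{l,t}\omega^{(t'-t)l}\beta_l\,G(p,j,t).
\end{align*}
The operator $\alpha_1$ is a Fourier multiplier in the last variable with contractive
symbol $(\beta_l)$, so it is a contraction. By \eqref{weyl}, the orthonormality of
the $W_p$, and Parseval's identity in the variable $b$,
\begin{align*}
\langle\alpha_2(f\otimes\xi),\alpha_2(f'\otimes\xi')\rangle
&=\frac1m\sum_j\tr\big(R_j(f')^*R_j(f)\big)\,\langle\xi,\xi'\rangle\\
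&=\frac1{m^2}\sum_{a,b}f(a,b)\overline{f'(a,b)}\,\langle\xi,\xi'\rangle .
\end{align*}
Thus $\alpha_2$ is an isometry. Let $\Delta_3(f)$ be multiplication by $f$ on $K_3$,
and let $\Delta_2(g)$ and $\Delta_1(h)$ be multiplication by $g(p,j,t)$ and $h(p,t)$
on $K_2$. These operators are diagonal in the natural orthonormal bases, and the
product in Definition \ref{length} is $\Phi(h,g,f)$.

Next define a complex linear map $s_0:M_n\to E$ by
\[
s_0(x)\big((p',t'),(p,j,t),(a,b)\big)
=\mathbf 1_{p=p'}\,\zeta^{bj}\sum_{l'}\mu(O_{l'})\,\omega^{(t-t')l'}
\tr\big(W_{j+a}^*\,c_{l'}\,x\,W_p^*\big).
\]
To compute $\Phi(s_0(x))$, sum first over $a$ and $b$ using \eqref{weyl}, and then
over $t$ and $t'$. This gives
\begin{align*}
\Phi(s_0(x))&=\frac1{m^2L^2}\sum_{p,j}\ \sum_{l,l',t,t'}\omega^{(t'-t)(l-l')}
\mu(O_{l'})\,\beta_l\,c_{l'}\,x\,W_p^*W_p\\
&=\sum_l\mu(O_l)\,\beta_lc_l\,x=(1-\delta)x .
\end{align*}

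It remains to estimate $\|s_0\|$. Fix a unitary $U$. For $V\in U(n)$ put
$y_p=VW_pU^*$, and let $\kappa_p\in\Z_L$ be the index with $y_p\in O_{\kappa_p}$.
These indices are defined for almost every $V$. For each $a,b$, the vector
$\big(\zeta^{bj}\tr(W_{j+a}^*V)\big)_j$ has Euclidean norm one. Let $F_{V,a,b}$ be a
function associated with it by Lemma \ref{kh}. With independent random signs
$(\sigma_p)$ and $(\theta_j)$, set
\[
h(p',t')=\sigma_{p'}\,\omega^{-t'\kappa_{p'}},\qquad
g(p,j,t)=\sigma_p\,\theta_j\,\omega^{t\kappa_p},\qquad
f(a,b)=F_{V,a,b}(\theta).
\]
Let $T_V\in E$ be the average of $h\otimes g\otimes f$ over the signs. Then
$\|T_V\|\le\sqrt3$, and
\[
T_V\big((p',t'),(p,j,t),(a,b)\big)
=\mathbf 1_{p=p'}\,\zeta^{bj}\,\omega^{(t-t')\kappa_p}\tr(W_{j+a}^*V).
\]
In particular $T_V$ is a Borel function of $V$. Each entry involves only one of the
indices $\kappa_p$. For that $p$ we substitute $V=y_pUW_p^*$, and note that $y_p$ is
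Haar distributed when $V$ is. Therefore
\[
\int\omega^{(t-t')\kappa_p}\,V\,d\mu(V)
=\sum_{l'}\mu(O_{l'})\,\omega^{(t-t')l'}c_{l'}\,U\,W_p^* .
\]
It follows that $\int T_V\,d\mu(V)=s_0(U)$, so that $\|s_0(U)\|\le\sqrt3$. Every
contraction in $M_n$ is the mean of two unitaries, hence $\|s_0\|\le\sqrt3$. Now take
$s=(1-\delta)^{-1}s_0$, and observe that $\sqrt3/0.99<7/4$.
\end{proof}

For each $n$ we fix $I_1,I_2,I_3,\Phi$ and $s$ as in the theorem. Put
$Q=|I_1|+|I_2|+|I_3|$. We write a point of $\C^Q$ as a triple $d=(d_1,d_2,d_3)$ with
$d_i\in\ell^\infty(I_i)$. In this way $\Phi$ is also an $M_n$-valued polynomial on
$\C^Q$, of norm at most one on $\D^Q$. For the rest of the paper,
\[
\gamma=15/4 .
\]

\begin{corollary}\label{bary}
There are points $d^1,\dots,d^R\in\D^Q$ and smooth functions
$\lambda_1,\dots,\lambda_R:\mathbb B_n\to[0,1]$ such that $\sum_r\lambda_r=1$ and
\begin{equation}\label{comb}
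\frac2\gamma\,s(x)=\sum_{r=1}^R\lambda_r(x)\ d^r_1\otimes d^r_2\otimes d^r_3
\qquad(x\in\mathbb B_n).
\end{equation}
\end{corollary}

\begin{proof}
Since $(2/\gamma)\|s\|\le14/15$, the set $\{(2/\gamma)s(x):\|x\|\le1\}$ is a compact
subset of the open unit ball of $E$. Cover it by the interiors of finitely many
simplices of full real dimension, with vertices in that open ball. Each vertex is a
finite convex combination of tensors $d_1\otimes d_2\otimes d_3$ with $d\in\D^Q$, by
the definition of the projective norm. Using barycentric coordinates, we can thus
write the points of each simplex as convex combinations of finitely many fixed such
tensors, with affine coefficients. Combine these expressions by a smooth partition of
unity.
\end{proof}

\begin{remark}\label{dil}
Let $M$ be a dual operator algebra with a commutative $W^*$-cover $\mathcal D$. The
$\mathcal D$-dilation of the free module $E\otimes M$, in the sense of
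\cite[Section 2]{K}, is $E\otimes\mathcal D$. For $x\in M_n(M)$ with $\|x\|<1$, the
functions $\lambda_r\circ x$ form a partition of unity in $\mathcal D$, and in general
they do not belong to $M$. So the separate terms of \eqref{comb} lie only in the
dilation. Their sum lies in $E\otimes M$, because $s$ is complex linear. This is what
makes the moments in Lemma \ref{dens} below holomorphic.
\end{remark}

\section{Extensions of annihilating measures}

To keep an algebra proper while adjoining variables, we must keep a measure that
annihilates it. We use measures of a special form, which can be cut off by smooth
functions.

A {\em field} on $\C^N$ is a smooth compactly supported map $\tau:\C^N\to\C^N$. We put
\[
\dv\tau=\sum_{j=1}^N\frac{\partial\tau_j}{\partial\bar z_j}.
\]
This function is supported in $\supp\tau$. Integration by parts shows that
$\int q\dv\tau=0$ for every polynomial $q$.

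\begin{definition}
Let $\tau$ be a field on $\C^N$, and let $\ep>0$. A field $\tau'$ on
$\C^N\times\C^{N'}$ is an {\em $\ep$-extension} of $\tau$ if the following hold:
\begin{enumerate}
\item $\supp\tau'\subset\supp\tau\times\C^{N'}$.
\item There is a continuous function $\Pi\ge0$ on $\supp\tau\times\C^{N'}$, with
$\int\Pi(z,w)\,dw=1$ for every $z\in\supp\tau$, such that
$\|\dv\tau'-(\dv\tau)\Pi\|_1\le\ep$.
\end{enumerate}
\end{definition}

Here $(\dv\tau)\Pi$ is taken to be zero for $z\notin\supp\tau$. By Fubini's theorem,
an $\ep$-extension satisfies
\begin{equation}\label{keep}
\|\dv\tau'\|_1\le\|\dv\tau\|_1+\ep,\qquad
\Big|\int\bar z_1\dv\tau'-\int\bar z_1\dv\tau\Big|\le\ep\sup_{\supp\tau}|z_1| .
\end{equation}

The next lemma is a classical case of Serre duality. We include a direct proof.

\begin{lemma}\label{dbar}
Suppose that $g\in C_c^\infty(\D^Q)$ and that $\int qg=0$ for all polynomials $q$.
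Then $g=\dv\eta$ for a field $\eta$ supported in $\D^Q$.
\end{lemma}

\begin{proof}
Choose $r<r'<1$ with $\supp g\subset r\D^Q$, and $\psi\in C_c^\infty(\D)$ equal to
$1$ on $r'\D$. Let $C_j$ be the Cauchy transform in the $j$th variable, that is,
convolution in that variable with $1/(\pi w_j)$. For smooth compactly supported $f$,
the function $C_jf$ is smooth and $\partial(C_jf)/\partial\bar w_j=f$. Put $g_0=g$,
and for $j=1,\dots,Q$ put
\[
\eta_j=\psi(w_j)\,C_jg_{j-1},\qquad g_j=-(\bar\partial\psi)(w_j)\,C_jg_{j-1}.
\]
By induction these functions lie in $C_c^\infty(\D^Q)$, and $g_{j-1}$ vanishes unless
$|w_i|\le r$ for all $i\ge j$. Hence $\psi(w_j)g_{j-1}=g_{j-1}$, and so
$\partial\eta_j/\partial\bar w_j=g_{j-1}-g_j$. Thus $\dv\eta=g-g_Q$, where
\[
g_Q(w)=\Big(\frac{-1}\pi\Big)^Q\prod_j(\bar\partial\psi)(w_j)
\int\frac{g(v)}{\prod_j(w_j-v_j)}\,dv .
\]
If the factor in front of the integral is nonzero, then $|w_j|\ge r'$ for every $j$.
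In that case the kernel is a uniform limit of polynomials in $v$ on $r\D^Q$, and the
integral is zero. Therefore $g_Q=0$.
\end{proof}

\begin{lemma}\label{dens}
There are probability densities $\rho_1,\dots,\rho_R\in C_c^\infty(\D^Q)$ such that
the densities $\rho(x,w)=\sum_r\lambda_r(x)\rho_r(w)$, for $x\in\mathbb B_n$, satisfy:
\begin{enumerate}
\item For each polynomial $q$ on $\C^Q$, the function
$x\mapsto\int q(w)\rho(x,w)\,dw$ is holomorphic.
\item $\gamma\int\Phi(w)\rho(x,w)\,dw=x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the probability measure on the torus $\mathbb T^3$ with density
$1+\operatorname{Re}(t_1t_2t_3)$ with respect to Haar measure. Let $\mu_r$ be its
image under $t\mapsto(t_1d^r_1,t_2d^r_2,t_3d^r_3)$. Let $\rho_r$ be the convolution
of $\mu_r$ with a smooth radial probability density, of support so small that
$\rho_r\in C_c^\infty(\D^Q)$. By the mean value property, $\rho_r$ and $\mu_r$ give
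the same integral to each polynomial.

Let $q$ be a nonconstant monomial, of degrees $(k_1,k_2,k_3)$ in the three groups of
variables. Then $\int q\rho_r=q(d^r)/2$ if $(k_1,k_2,k_3)=(1,1,1)$, and
$\int q\rho_r=0$ otherwise. In the first case $q$ is trilinear, hence a linear
functional on $E$, and \eqref{comb} gives
\[
\int q(w)\rho(x,w)\,dw=\gamma^{-1}q(s(x)).
\]
This is complex linear in $x$. Since constants have constant integral, (1) follows.
Applying the same formula to the entries of $\Phi$ gives (2).
\end{proof}

We can now adjoin an approximate factorization of a matrix of polynomials. We take
many independent copies of the new variables. The factorization is then almost correct
with high probability, and the remaining set can be cut away at small cost.

\begin{theorem}\label{ext}
Let $\tau$ be a field on $\C^N$, let $x$ be an $M_n$-valued polynomial on $\C^N$ with
$\|x(z)\|<1$ on $\supp\tau$, and let $\ep>0$. Then for some $J\ge1$ there is an
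$\ep$-extension $\tau'$ of $\tau$ on $\C^N\times(\C^Q)^J$ such that every point
$(z,w^1,\dots,w^J)$ of $\supp\tau'$ satisfies
\begin{equation}\label{close}
w^1,\dots,w^J\in\D^Q\qquad\text{and}\qquad
\Big\|x(z)-\frac\gamma J\sum_{i=1}^J\Phi(w^i)\Big\|\le\ep .
\end{equation}
\end{theorem}

\begin{proof}
The open set $\Omega=\{z:\|x(z)\|<1\}$ contains $\supp\tau$. For $z\in\Omega$ put
$\varrho(z,w)=\rho(x(z),w)$. Let $\mathcal V$ be the finite dimensional space of those
linear combinations of $\rho_1,\dots,\rho_R$ which annihilate all polynomials. By
Lemma \ref{dens}~(1), each derivative $(\partial\varrho/\partial\bar z_j)(z,\cdot)$
lies in $\mathcal V$. Hence
\[
z\mapsto\sum_j\tau_j(z)\frac{\partial\varrho}{\partial\bar z_j}(z,\cdot),
\]
extended by zero outside $\Omega$, is a smooth $\mathcal V$-valued function supported
in $\supp\tau$. Applying Lemma \ref{dbar} to a basis of $\mathcal V$, we obtain a
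smooth map $\eta:\C^N\times\C^Q\to\C^Q$, with compact support in
$\supp\tau\times\D^Q$, such that
\begin{equation}\label{eta}
\sum_k\frac{\partial\eta_k}{\partial\bar w_k}
=\sum_j\tau_j\,\frac{\partial\varrho}{\partial\bar z_j}.
\end{equation}

For $J\ge1$ and $w=(w^1,\dots,w^J)$, put
\[
\Pi(z,w)=\prod_{i=1}^J\varrho(z,w^i),\qquad
\Pi_i(z,w)=\prod_{i'\ne i}\varrho(z,w^{i'}).
\]
Let $\xi$ be the field on $\C^N\times(\C^Q)^J$ whose component in the $z$ variables is
$\tau(z)\Pi$, and whose component in the $w^i$ variables is $-\eta(z,w^i)\Pi_i$. Its
support lies in $\supp\tau\times(\D^Q)^J$. When we compute $\dv\xi$, the term in which
a $\bar z$-derivative falls on the $i$th factor of $\Pi$ cancels with the contribution
of the $w^i$ component, by \eqref{eta}. Thus
\[
\dv\xi=(\dv\tau)\Pi .
\]

Fix a smooth function $\chi_0:M_n\to[0,1]$ which equals $1$ on matrices of norm at most
$\ep/2$ and vanishes on matrices of norm at least $\ep$. Define
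\[
e(z,w)=\frac1J\sum_{i=1}^J\big(\gamma\Phi(w^i)-x(z)\big),\qquad
\chi=\chi_0\circ e,\qquad \tau'=\chi\,\xi .
\]
Then \eqref{close} holds on $\supp\tau'$, and
\begin{equation}\label{err}
\begin{split}
\dv\tau'-(\dv\tau)\Pi={}&(\chi-1)(\dv\tau)\Pi
+\sum_j\frac{\partial\chi}{\partial\bar z_j}\,\tau_j\,\Pi\\
&-\sum_{i=1}^J\sum_k\frac{\partial\chi}{\partial\bar w^i_k}\,\eta_k(z,w^i)\,\Pi_i .
\end{split}
\end{equation}
Every term on the right vanishes where $\|e\|<\ep/2$. By the chain rule there is a
constant $C$, independent of $J$, such that on $\supp\tau\times(\D^Q)^J$
\[
\Big|\frac{\partial\chi}{\partial\bar z_j}\Big|\le C,\qquad
\Big|\frac{\partial\chi}{\partial\bar w^i_k}\Big|\le\frac CJ .
\]

Fix $z\in\supp\tau$, and let the $w^i$ be independent with density $\varrho(z,\cdot)$.
The matrices $\gamma\Phi(w^i)-x(z)$ have mean zero by Lemma \ref{dens}~(2). Their
operator norms are less than $5$, so their Hilbert-Schmidt norms are less than
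$5\sqrt n$. Hence $\Ex\|e\|^2\le25n/J$. The same bound holds if one of the $w^i$ is
instead held fixed at an arbitrary point of $\D^Q$, because the cross terms in the
squared Hilbert-Schmidt norm still have mean zero. In both cases Chebyshev's
inequality shows that $\|e\|\ge\ep/2$ has probability at most $100n/(J\ep^2)$.

We use the first case for the terms of \eqref{err} containing $\Pi$, and the second
for those containing $\Pi_i$. Integrating over the remaining variables gives
\[
\|\dv\tau'-(\dv\tau)\Pi\|_1\le\frac{100\,n}{J\ep^2}
\Big(\|\dv\tau\|_1+C\sum_j\|\tau_j\|_1+C\sum_k\|\eta_k\|_1\Big).
\]
The expression in parentheses does not depend on $J$. So the right side is at most
$\ep$ when $J$ is large.
\end{proof}

A simpler extension adjoins a function with prescribed real part.

\begin{proposition}\label{dir}
Let $\tau$ be a field on $\C^N$, let $\varphi$ be a smooth real function on $\C^N$, and
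let $\ep>0$. Then there is an $\ep$-extension $\tau'$ of $\tau$ on $\C^N\times\C$ such
that $|\operatorname{Re}w-\varphi(z)|\le\ep$ for $(z,w)\in\supp\tau'$.
\end{proposition}

\begin{proof}
Put $k=\sum_j\tau_j\,\partial\varphi/\partial\bar z_j$. Choose smooth compactly
supported probability densities $a$ and $b$ on $\mathbb R$, with
$\supp a\subset[-\ep,\ep]$ and $\|k\|_1\|b'\|_1\le\ep$. The last condition is met by
dilating any fixed such density. Set
\[
\Pi(z,w)=a(\operatorname{Re}w-\varphi(z))\,b(\operatorname{Im}w),\qquad
\tau'=(\tau\Pi,\,2k\Pi).
\]
The two terms of $\dv\tau'$ that contain $a'$ cancel, leaving
\[
\dv\tau'=(\dv\tau)\Pi
+i\,k(z)\,a(\operatorname{Re}w-\varphi(z))\,b'(\operatorname{Im}w).
\]
The last term has $L^1$ norm $\|k\|_1\|b'\|_1$.
\end{proof}

\section{The Main Theorem}

\begin{definition}
The {\em similarity degree} $d(A)$ of a unital operator algebra $A$ is the infimum of
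the numbers $d\ge0$ for which there is a constant $K$ such that
$\|u\|_{cb}\le K\|u\|^d$ for all Hilbert spaces $H$ and all bounded unital
homomorphisms $u:A\to B(H)$.
\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
There is a proper, antisymmetric, Dirichlet uniform algebra $A$ on a compact metrizable
space $X$ with the following properties:
\begin{enumerate}
\item For every $n$, each $x\in M_n(A)$ with $\|x\|<1$ belongs to $4\F_n(A)$.
\item Every bounded unital homomorphism $u:A\to B(H)$ satisfies
$\|u\|_{cb}\le4\|u\|^3$. There is an invertible $S\in B(H)$ with
$\|S\|\,\|S^{-1}\|\le4\|u\|^3$ such that $S^{-1}u(\cdot)S$ is completely contractive.
\item Every contractive unital homomorphism $u:A\to B(H)$ is completely contractive.
\item $d(A)=3$.
\end{enumerate}
\end{theorem}

We will use three known results. Paulsen's theorem \cite{Pa} says that for a completely
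bounded unital homomorphism $u$ from a unital operator algebra into $B(H)$, there is an
invertible $S$ with $\|S\|\,\|S^{-1}\|\le\|u\|_{cb}$ such that $S^{-1}u(\cdot)S$ is
completely contractive. Pisier's theorem \cite[Theorem 5.1]{P2} says that $d(A)\ge3$ if
$A$ is a proper uniform algebra whose contractive unital homomorphisms into $B(H)$ are
completely bounded. The theorem of Bishop and Glicksberg \cite[Section II.13]{G} implies
that a proper uniform algebra has a maximal set of antisymmetry with more than one
point. Such a set is an intersection of peak sets, and the restriction of the algebra to
it is closed and antisymmetric.

The construction itself is contained in the next lemma.

\begin{lemma}\label{limit}
There is a proper Dirichlet algebra $B$ on a compact set $Y\subset\C^{\mathbb N}$ such
that, for every $n$, the closed unit ball of $M_n(B)$ is contained in $4\F_n(B)$.
\end{lemma}

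\begin{proof}
Consider all square matrices of polynomials in $z_1,z_2,\dots$ with coefficients in
$\mathbb Q+i\mathbb Q$, and all real polynomials in the variables
$\operatorname{Re}z_j,\operatorname{Im}z_j$ with rational coefficients. Let
$(t_k)_{k\ge1}$ be a list in which each of these objects occurs infinitely often. Put
$\ep_k=2^{-k-1}$.

We define fields $\tau^{k}$ on $\C^{N_k}$ inductively, and write $Y_k=\supp\tau^k$. Let
$N_0=1$, and let $\tau^0$ be a smooth probability density supported in $\D$. Then
$\int\bar z_1\dv\tau^0=-1$. Given $\tau^{k-1}$, we choose an $\ep_k$-extension $\tau^k$
of it as follows.
\begin{enumerate}
\item If $t_k$ is a matrix of polynomials in the first $N_{k-1}$ variables, of norm less
than one on $Y_{k-1}$, we apply Theorem \ref{ext} with $x=t_k$.
\item If $t_k$ is a real polynomial in the first $N_{k-1}$ variables, we apply
Proposition \ref{dir} with $\varphi=t_k$.
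\item Otherwise we apply Proposition \ref{dir} with $\varphi=0$.
\end{enumerate}
The integers $N_k$ increase strictly, and the coordinate projection maps $Y_k$ into
$Y_{k-1}$. In particular $|z_1|\le1$ on each $Y_k$. Since $\sum_k\ep_k=1/2$, it follows
from \eqref{keep} that for all $k$
\begin{equation}\label{unif}
\|\dv\tau^k\|_1\le K:=\|\dv\tau^0\|_1+\frac12,\qquad
\Big|\int\bar z_1\dv\tau^k\Big|\ge\frac12 .
\end{equation}
So each $Y_k$ is nonempty and compact, and hence so is the inverse limit
\[
Y=\{z\in\C^{\mathbb N}:(z_1,\dots,z_{N_k})\in Y_k\text{ for all }k\}.
\]
Let $B$ be the closure of the polynomials in $C(Y)$. This is a uniform algebra on $Y$.

If $g$ is a continuous matrix-valued function of finitely many coordinates, then
\begin{equation}\label{sup}
\sup_Y\|g\|=\lim_k\ \sup_{Y_k}\|g\| .
\end{equation}
Indeed, the suprema on the right are defined for large $k$, they decrease, and they
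dominate the left side. If $c$ is their limit, then the sets
$\{z\in Y_k:\|g(z)\|\ge c\}$ form an inverse system of nonempty compact sets. A point of
its limit is a point of $Y$ at which $\|g\|\ge c$.

Let $q$ be a polynomial. For large $k$, by \eqref{unif},
\[
\frac12\le\Big|\int(\bar z_1-q)\dv\tau^k\Big|\le K\sup_{Y_k}|\bar z_1-q| .
\]
By \eqref{sup}, the distance from $\bar z_1$ to $B$ is at least $1/(2K)$. Thus $B$ is
proper.

Each real polynomial $\varphi$ in our list is treated by (2) for infinitely many $k$,
and then $|\operatorname{Re}z_{N_k}-\varphi|\le\ep_k$ on $Y$. By the Stone-Weierstrass
theorem, $B$ is Dirichlet.

Finally, let $x\in M_n(B)$ with $\|x\|\le1$. Choose a matrix $x'$ from our list with
$\sup_Y\|x'\|<1$ and $\|x-x'\|\le1/(8n^2)$. By \eqref{sup}, $x'$ is treated by (1) at
some stage $k$ with $\ep_k\le1/(8n^2)$. The coordinates adjoined at this stage are
bounded by one on $Y$. Hence $y=J^{-1}\sum_i\Phi(w^i)$ belongs to $\F_n(B)$, by Theorem
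\ref{lift} and Lemma \ref{convex}. By \eqref{close} we have
$\|x-\gamma y\|\le1/(4n^2)$. Using Lemma \ref{convex} again, we conclude that
\[
x\in\tfrac{15}4\,\F_n(B)+\tfrac14\,\F_n(B)=4\,\F_n(B). \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $B$ and $Y$ be as in Lemma \ref{limit}. Let $X\subset Y$ be a maximal set of
antisymmetry for $B$ with more than one point, and put $A=B|_X$. Then $A$ is an
antisymmetric uniform algebra on $X$, and so it is proper. It is Dirichlet by the Tietze
extension theorem.

Let $x\in M_n(A)$ with $\|x\|<1$, and choose $\tilde x\in M_n(B)$ extending $x$. Finite
intersections of peak sets are peak sets. So by compactness there is a peak set that
contains $X$ and lies in the open set $\{z:\|\tilde x(z)\|<1\}$. If $g\in B$ peaks on it,
then $\|g^k\tilde x\|\le1$ for large $k$. Thus $g^k\tilde x\in4\F_n(B)$, and restricting
the factorization to $X$ proves (1).

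Assertion (2) follows from (1), Lemma \ref{convex} and Paulsen's theorem. For (3), a
unital contraction $u:A\to B(H)$ extends to a positive map on the closure of $A+\bar A$,
which is $C(X)$. Positive maps on $C(X)$ are completely positive, so $u$ is completely
contractive. Finally, $d(A)\le3$ by (2), and $d(A)\ge3$ by (3) and Pisier's theorem.
\end{proof}

\section{Bounded normal Hilbert modules and $W^*$-covers}

We close with the version of the main theorem for dual operator algebras. A {\em normal
representation} of $M$ is a weak$^*$-continuous, unital, completely contractive
homomorphism into some $B(H)$. The maximal $W^*$-cover $W^*_{\max}(M)$ has the property
that each normal representation of $M$ extends to a normal $*$-representation of it
(see \cite{BS}, \cite{K}). Thus the selfadjoint covers of $M$ ordinarily account only for
its completely bounded actions. For the algebra below they account for all bounded
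weak$^*$-continuous actions on Hilbert space.

\begin{theorem}
There is a non-selfadjoint dual operator algebra $M$, with a commutative $W^*$-cover
$\mathcal D$, such that every bounded weak$^*$-continuous unital homomorphism
$\pi:M\to B(H)$ has the following properties:
\begin{enumerate}
\item $\|\pi\|_{cb}\le4\|\pi\|^3$, and $\pi$ is similar to a normal representation of $M$.
\item $\pi$ extends to a completely bounded weak$^*$-continuous homomorphism on
$W^*_{\max}(M)$.
\item There are a normal $*$-representation $\sigma$ of $\mathcal D$ on a Hilbert space
$K$, and operators $V:H\to K$ and $W:K\to H$ with $\|V\|\,\|W\|\le4\|\pi\|^3$, such that
$\pi(a)=W\sigma(a)V$ for all $a\in M$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $A$ and $X$ be as in Theorem \ref{main}. Put $\mathcal D=C(X)^{**}$, and let
$M=A^{**}$ be the weak$^*$-closure of $A$ in $\mathcal D$. Since $A$ generates $C(X)$ as a
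$C^*$-algebra, $M$ generates $\mathcal D$ as a $W^*$-algebra. Since $A$ is proper, the
Hahn-Banach theorem gives $M\ne\mathcal D$. Hence $M$ is not selfadjoint.

By Goldstine's theorem, the unit ball of $M_n(A)$ is weak$^*$-dense in that of
$M_n(M)=M_n(A)^{**}$. As $\pi_n$ is weak$^*$-continuous, Theorem \ref{main} gives
$\|\pi\|_{cb}\le4\|\pi\|^3$. By Paulsen's theorem, $\pi_0=S^{-1}\pi(\cdot)S$ is completely
contractive for some $S$ with $\|S\|\,\|S^{-1}\|\le4\|\pi\|^3$. It is also
weak$^*$-continuous, which proves (1). To obtain (2), extend $\pi_0$ to $W^*_{\max}(M)$ and
conjugate back by $S$.

For (3), extend $\pi_0|_A$ to a unital completely positive map on $C(X)$, as in the proof of
Theorem \ref{main}. By Stinespring's theorem this map has the form $V_0^*\sigma(\cdot)V_0$,
with $V_0$ an isometry and $\sigma$ a $*$-representation. Extend $\sigma$ normally to
$\mathcal D$. By weak$^*$-density, $\pi_0(a)=V_0^*\sigma(a)V_0$ for all $a\in M$. Now take
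$V=V_0S^{-1}$ and $W=SV_0^*$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Tel} C. H. Bennett, G. Brassard, C. Cr\'epeau, R. Jozsa, A. Peres and
W. K. Wootters, {\em Teleporting an unknown quantum state via dual classical and
Einstein-Podolsky-Rosen channels}, Phys. Rev. Lett. {\bf 70} (1993), 1895--1899.

\bibitem{B} D. P. Blecher, {\em Modules over operator algebras, and the maximal
$C^*$-dilation}, J. Funct. Anal. {\bf 169} (1999), 251--288.

\bibitem{BLM} D. P. Blecher and C. Le Merdy, {\em Operator algebras and their modules: an
operator space approach}, Oxford Univ. Press, 2004.

\bibitem{BP} D. P. Blecher and V. I. Paulsen, {\em Explicit construction of universal
operator algebras and applications to polynomial factorization}, Proc. Amer. Math. Soc.
{\bf 112} (1991), 839--850.

\bibitem{BS} D. P. Blecher and B. Solel, {\em A double commutant theorem for operator
algebras}, J. Operator Theory {\bf 51} (2004), 435--453.

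\bibitem{BY} Z. Brakerski and H. Yuen, {\em Quantum garbled circuits}, Proc. 54th ACM
Symposium on Theory of Computing, 2022.

\bibitem{CPV} F. Cabello S\'anchez, D. P\'erez-Garc\'{\i}a and I. Villanueva,
{\em Unexpected subspaces of tensor products}, J. London Math. Soc. {\bf 74} (2006),
512--526.

\bibitem{C} B. J. Cole, {\em One-point parts and the peak point conjecture}, Ph.D. thesis,
Yale University, 1968.

\bibitem{G} T. W. Gamelin, {\em Uniform algebras}, Prentice-Hall, 1969.

\bibitem{I} A. J. Izzo, {\em A nontrivial uniform algebra Dirichlet on its maximal ideal
space}, arXiv:2403.19583.

\bibitem{K} U. Kashyap, {\em A Morita theorem for dual operator algebras}, J. Funct. Anal.
{\bf 256} (2009), 3545--3567.

\bibitem{Kil} J. Kilian, {\em Founding cryptography on oblivious transfer}, Proc. 20th ACM
Symposium on Theory of Computing, 1988, 20--31.

\bibitem{Ki} S. V. Kislyakov, {\em Similarity problem for certain martingale uniform
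algebras}, Zap. Nauchn. Sem. POMI {\bf 270} (2000), 90--102; English transl., J. Math. Sci.
{\bf 115} (2003), 2141--2146.

\bibitem{OAI} OpenAI, {\em Kadison's similarity theorem through uniform derivation
estimates}, preprint, September 2026, github.com/openai/math.

\bibitem{Pa} V. I. Paulsen, {\em Completely bounded homomorphisms of operator algebras},
Proc. Amer. Math. Soc. {\bf 92} (1984), 225--228.

\bibitem{P1} G. Pisier, {\em A polynomially bounded operator on Hilbert space which is not
similar to a contraction}, J. Amer. Math. Soc. {\bf 10} (1997), 351--369.

\bibitem{P2} G. Pisier, {\em The similarity degree of an operator algebra}, St. Petersburg
Math. J. {\bf 10} (1999), 103--146; arXiv:math/9706211.

\bibitem{P3} G. Pisier, {\em Similarity problems and length}, Taiwanese J. Math. {\bf 5}
(2001), 1--17.

\end{thebibliography}

\end{document}
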